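\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Strictly convex functionals]{Minimizers of strictly convex functionals in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De Silva and Savin asked whether strict convexity of $F$ forces the Lipschitz minimizers of $\int F(\nabla u)\,dx$ to be $C^1$. We settle the two remaining dimensions. In $\R^2$ the answer is yes, with no further hypothesis on $F$. In $\R^3$ it is no, even if $F$ is $C^1$ everywhere and is smooth with $D^2F>0$ away from four points. This shows that Mooney's regularity theorem for finitely many coplanar degeneracies is optimal, as he conjectured.
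\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the functional
\begin{equation}\label{Functional}
E(u)=\int_{B_1}F(\nabla u)\,dx,
\end{equation}
where $B_1\subset\R^n$ and $F:\R^n\to\R$ is convex. A function $u\in W^{1,\infty}(B_1)$ is a Lipschitz minimizer if no perturbation in $C^1_0(B_1)$ lowers $E$. For $F\in C^1$ this is equivalent to the weak form of
\begin{equation}\label{EL}
\operatorname{div}(\nabla F(\nabla u))=0.
\end{equation}
The degeneracy set $D_F$ is the complement of the largest open set on which $F$ is $C^2$ with $D^2F>0$. If $D_F$ is empty, then $\nabla u$ is continuous by the De Giorgi--Nash theorem. If $F$ is affine on a segment, then $\nabla u$ can jump. De Silva and Savin \cite{DS} asked about the range in between:
\begin{equation}\label{Question}
\text{\it Does strict convexity of $F$ imply that Lipschitz minimizers are $C^1$?}
\end{equation}

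In the plane, the known results involve the closed sets $D_-$ and $D_+$ where the lower and upper bounds for $D^2F$ fail. De Silva and Savin proved $C^1$ regularity if $D_-$ is finite or $D_-\cap D_+$ is empty. For $F\in C^1$, Lacombe and Lamy \cite{LL} allowed $D_-\cap D_+$ to be finite. Lamy and Tione \cite{LT}, using work of Lacombe \cite{L}, allowed it to lie in a countable disjoint union of boundaries of strictly convex sets. They also showed that the singular set is $\mathcal H^1$-null for every strictly convex $F\in C^1$.

In higher dimensions, Mooney \cite{M1} built on \cite{DS} and \cite{CF} to prove $C^1$ regularity when $F\in C^1$ and $D_F$ is a finite subset of a $2$-plane. He also gave a negative answer to (\ref{Question}) in $\R^4$, with $D_F$ a two-dimensional torus. He conjectured that there is a singular minimizer in $\R^3$ for which $D_F$ consists of four non-coplanar points (see also the survey \cite{M2}).

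We first show that the answer to (\ref{Question}) is yes for $n=2$. We then construct the conjectured four-point example. Thus the answer is yes exactly when $n\le 2$.

\begin{rem}
The planar result uses the variational structure in an essential way. Lacombe and Lamy \cite[Theorem 1.5]{LL} found a continuous strictly monotone field $G$ on $\R^2$ such that $\operatorname{div}G(\nabla u)=0$ has a Lipschitz solution that is not $C^1$.
\end{rem}

Section \ref{Statements} contains the precise statements and the ideas of the proofs. The regularity theorem is proved in Section \ref{C1Proof}, and the example is built in Section \ref{CounterexProof}. An extension lemma needed for the example is proved in the Appendix.

\section{Statements of Results}\label{Statements}
Our first result does not assume that $F$ is differentiable.

\begin{thm}\label{C1}
Let $F:\R^2\to\R$ be strictly convex, and let $u$ be a Lipschitz minimizer of (\ref{Functional}). Then $u\in C^1(B_1)$. In $B_{1/2}$, the gradient of $u$ has a modulus of continuity determined by $F$ and $\|\nabla u\|_{L^\infty(B_1)}$.
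\end{thm}

The proof works with the stress $\sigma=\nabla F(\nabla u)$ of smooth approximations. Its Jacobian has a sign and has bounded mass, as in \cite{DS}, and we use the duality between $\nabla u$ and $\sigma$ that is exploited in \cite{LL}. Under blow-up the Jacobian concentrates at the origin. Lamy and Tione \cite{LT} used this type of concentration to prove that blow-ups are one-homogeneous when the degeneracy lies on curves. We use it to find many level curves of the components of $\sigma$ that leave the origin and along which $\nabla u$ and $\sigma$ are almost constant. These curves lead to a one-dimensional identity that contradicts strict convexity.

Our second result is:

\begin{thm}\label{Counterex}
Let $n\ge3$, and let $V\subset\R^n$ consist of four points that do not lie in a $2$-plane. There is a strictly convex $F\in C^1(\R^n)\cap C^\infty(\R^n\setminus V)$ with $D_F=V$ such that (\ref{Functional}) has a nonlinear one-homogeneous Lipschitz minimizer. For $n=3$ the minimizer is $C^1$ away from the origin.
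\end{thm}

Recall that by \cite[Theorem 2.1]{M1}, Lipschitz minimizers are $C^1$ if $F\in C^1$ is convex and $D_F$ is a finite subset of a $2$-plane. Together the two theorems give:

\begin{cor}
Let $D\subset\R^n$ be finite. Lipschitz minimizers are $C^1$ for all convex $F\in C^1(\R^n)$ with $D_F\subset D$ if and only if $D$ lies in a $2$-plane.
\end{cor}

As in \cite{MS} and \cite{M1}, we build the gradient image of the minimizer, prescribe $F$ and $\nabla F$ on it, and extend. The gradient image is a saddle surface with four horns. Like the hyperbolic hedgehog of Martinez-Maure \cite{MM}, it has two sheets that cross along two curves. We start with two graphs close to $\{z=xy\}$ that span four edges of a tetrahedron, and an integrand close to minus a harmonic mean of the barycentric coordinates. This integrand is affine along the four edges. We bend the edges to gain strict convexity, and then round them off.

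\begin{rem}
Theorem \ref{Counterex} proves the conjecture in \cite[Remark 2.2]{M1}. In \cite[Conjecture 2.4]{M1} the particular hedgehog of \cite{MM} is proposed as a candidate. Our surface is different, and we do not decide whether that one works. We also do not claim that $F$ is uniformly convex or $C^2$ at the four points.
\end{rem}

\section{Proof of Theorem \ref{C1}}\label{C1Proof}

\subsection{Preliminaries}
Let $|\nabla u|\le L$. Choose $a,b$ so that $a|p|^2-b$ lies below $F$ on $\overline B_{L+1}$ and above $F$ on $\partial B_{L+2}$, strictly in both cases. Replace $F$ by the maximum of the two functions in $B_{L+2}$, and by the quadratic outside. The new $F$ is strictly convex. By convexity $u$ is still a minimizer, and it is the only one in $u+H^1_0(B_1)$. The Legendre transform $H=F^*$ is $C^1$, and $\tau\in\partial F(p)$ if and only if $p=\nabla H(\tau)$.

Let $H_k$ be the mollification of $H$ at scale $1/k$, plus $|\cdot|^2/k$, and let $F_k=H_k^*$. The $F_k$ are smooth and uniformly elliptic, and they converge locally uniformly to $F$. Outside a fixed ball $B_{L'}$, each $D^2F_k$ is a constant multiple of the identity. Let $u_k$ be the minimizer for $F_k$ in $u+H_0^1(B_1)$. These functions are smooth in $B_1$ and bounded in $H^1$. Since $(\pm\partial_iu_k-L')_+$ is subharmonic, they have interior gradient bounds depending only on $F$ and $L$. By lower semicontinuity and uniqueness, $u_k\to u$.

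It therefore suffices to show the following. For each $\eta>0$ there are $r,k_0$, depending only on $\eta,F,L$, such that $|\nabla u_k(x)-\nabla u_k(y)|<\eta$ whenever $k\ge k_0$, $x,y\in B_{1/2}$ and $|x-y|<r$. For the rest of the section we assume that this fails along a sequence $k\to\infty$, where $u$ may depend on $k$.

Write $\sigma_k=\nabla F_k(\nabla u_k)=(\partial_2v_k,-\partial_1v_k)$. The equation gives $\det D^2u_k\le0$, with equality only where $D^2u_k=0$. Hence
\begin{equation}\label{Sign}
\det D\sigma_k\le0,\quad\text{with equality only where }D\sigma_k=0.
\end{equation}
Since $2\det D\sigma_k=-\partial_{ij}(\sigma_k^i\sigma_k^j)$, testing with a cutoff gives $\int_{B_{2/3}}|\det D\sigma_k|\le C$.

This integral is invariant under Lipschitz rescaling. We center at the points where the desired estimate fails, and choose the scale by the pigeonhole principle. Keeping the notation, we obtain uniformly Lipschitz $u_k,v_k$ on $B_3$ that vanish at $0$, radii $\rho_k\to0$, and points $x_k^1,x_k^2\in B_{\rho_k}$ such that
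\begin{equation}\label{Blowup}
\int_{B_3\setminus B_{\rho_k}}|\det D\sigma_k|\to0,\qquad \sigma_k(x^i_k)\to\tau^i,\qquad \nabla H(\tau^1)\ne\nabla H(\tau^2).
\end{equation}
From now on $u,v$ denote the uniform limits of $u_k,v_k$ along a subsequence, and $\sigma=(\partial_2v,-\partial_1v)$. We have
$$F_k(\nabla u_k)+H_k(\sigma_k)=\sigma_k\cdot\nabla u_k=\operatorname{div}(u_k\sigma_k).$$
In the limit $F(\nabla u)+H(\sigma)\le\sigma\cdot\nabla u$, that is, $\sigma\in\partial F(\nabla u)$ a.e. Let $Q=[-1,1]^2$. After a dilation by a generic factor in $(1,2)$, we may assume that
\begin{equation}\label{Generic}
u,v\text{ are differentiable and }\sigma\in\partial F(\nabla u)\text{ at $\mathcal H^1$-a.e. point of }\partial Q.
\end{equation}

\subsection{Level Curves of the Stress}
Let $A_k=Q\setminus B_{\rho_k}$. The \emph{cost} of a smooth arc $\Gamma\subset A_k$ is $\int_\Gamma|d\sigma_k|+|d\nabla u_k|$. The arc is \emph{crossing} if it joins $\partial B_{\rho_k}$ to $\partial Q$. If $\Gamma$ runs from $a$ to $b$ and $w$ is smooth, then
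\begin{equation}\label{Arc}
|w(b)-w(a)-\nabla w(a)\cdot(b-a)|=\Big|\int_\Gamma(b-x)\cdot d\nabla w\Big|\le3\int_\Gamma|d\nabla w|.
\end{equation}

\begin{lem}\label{Levels}
Given a unit vector $e$ and a bounded open interval $J\neq\emptyset$, there are regular values $c_k\in J$ of $\sigma_k\cdot e$ such that $Z_k=Q\cap\{\sigma_k\cdot e=c_k\}$ has the following properties. It misses the corners of $Q$, is transversal to $\partial A_k$, and contains no closed curve. Moreover $\int_{Z_k\cap A_k}|d\sigma_k|\to0$, and the largest cost of a component of $Z_k\cap A_k$ tends to $0$.
\end{lem}
\begin{proof}
Almost every level is regular, transversal and misses the corners. By (\ref{Sign}), $\sigma_k\cdot e^\perp$ is strictly monotone along each regular level curve, so no such curve is closed. By the coarea formula,
$$\int_\R\int_{A_k\cap\{\sigma_k\cdot e=c\}}|d\sigma_k|\,dc=\int_{A_k}|\det D\sigma_k|\le\eta_k^2$$
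for some positive $\eta_k\to0$. So the inner integral is at most $\eta_k$, except for a set of $c$ of measure at most $\eta_k$. For the remaining $c$, the map $\sigma_k$ sends each component monotonically onto a segment of length at most $\eta_k$ in the line $\{\tau\cdot e=c\}$.

It remains to control $\nabla u_k=\nabla H_k(\sigma_k)$. Let $\omega(c,\eta)$ be the supremum of the variation of $\nabla H$ along segments of length at most $\eta$ in this line, within a fixed large ball. Since $H$ is convex and $C^1$, the map $\nabla H$ is continuous and locally $BV$. Its restriction to a.e.\ line is thus continuous and of bounded variation in the ball, and that variation is integrable in $c$. By dominated convergence, $\int\omega(c,\eta_k)\,dc\to0$. The corresponding quantity for $\nabla H_k$, in a slightly smaller ball, is at most a mollification of $\omega(\cdot,\eta_k)$ plus $2\eta_k/k$. It therefore tends to $0$ in $L^1(J)$, and we can choose $c_k$.
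\end{proof}

Consider the triples $(x,\sigma_k(x),\min\{1,\operatorname{cost}\Gamma\})$, where $\Gamma$ is a crossing arc ending at $x\in\partial Q$. We pass to a subsequence along which the closures of these sets converge in the Hausdorff distance. Let $\cS$ be the compact set of pairs $(x,\tau)$ such that $(x,\tau,0)$ lies in the limit, and let $Y\subset\partial Q$ be its projection. Every element of $\cS$ is approximated along the whole sequence by crossing arcs with cost tending to $0$. Conversely, every subsequential limit of such arcs gives an element of $\cS$.

\begin{lem}\label{Gamma}
There is a continuous nonconstant map $\gamma:\partial Q\to\R^2$, constant on each component of $\partial Q\setminus Y$, such that $\gamma=\nabla u$ a.e.\ on $Y$ and
$$\tau\in\partial F(\gamma(x)),\quad u(x)=\gamma(x)\cdot x,\quad v(x)=\tau_1x_2-\tau_2x_1\qquad\text{for all }(x,\tau)\in\cS.$$
\end{lem}
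\begin{proof}
Let $\ell_\tau(y)=(\nabla H(\tau)\cdot y,\ \tau_1y_2-\tau_2y_1)$. If $\ell_\tau(y)=\ell_{\tau'}(y)$ for some $y\ne0$, then $\tau-\tau'$ is parallel to $y$ and $\nabla H(\tau)-\nabla H(\tau')$ is orthogonal to $y$. Since $\partial F$ is strictly monotone, we conclude that
\begin{equation}\label{RankOne}
\ell_\tau(y)=\ell_{\tau'}(y)\text{ for some }y\neq0\quad\Longrightarrow\quad\nabla H(\tau)=\nabla H(\tau').
\end{equation}
Let $(x,\tau)\in\cS$. A Hausdorff limit of approximating arcs is a continuum containing $0$ and $x$, and by (\ref{Arc}) we have $(u,v)=\ell_\tau$ on it. By (\ref{RankOne}), $\gamma(x):=\nabla H(\tau)$ is well defined on $Y$. It is continuous because $\cS$ is compact. If (\ref{Generic}) holds at $x$, then $\ell_{\sigma(x)}$ and $\ell_\tau$ agree on any limit of secant directions of the continuum at $x$. Hence $\nabla u(x)=\gamma(x)$.

Suppose that $\gamma(Y)\subset\{p\}$ for some $p$. By (\ref{Blowup}) we may assume that $\tau^1\notin\partial F(p)$. Choose $e$ with $\tau^1\cdot e>\max_{\partial F(p)}\tau\cdot e$ and $\tau^1\cdot e\ne\tau^2\cdot e$. Choose $J$ whose closure lies above this maximum and strictly between $\tau^1\cdot e$ and $\tau^2\cdot e$. The set $Z_k$ from Lemma \ref{Levels} meets $B_{\rho_k}$ and contains no closed curve, so it contains a crossing arc. In the limit we get $(x,\tau)\in\cS$ with $\tau\notin\partial F(p)$, a contradiction. So $\gamma$ takes at least two values.

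Finally, let $x,x'$ be the endpoints of a component of $\partial Q\setminus Y$, and suppose that $\gamma(x)\ne\gamma(x')$. The compact convex sets $\partial F(\gamma(x))$ and $\partial F(\gamma(x'))$ are disjoint, so they lie strictly on opposite sides of a strip $\{\tau\cdot e\in\overline J\}$. Take crossing arcs $\Gamma_k,\Gamma_k'$ with cost tending to $0$ that end at $x_k\to x$ and $x_k'\to x'$. They miss $Z_k$ for large $k$. Hence a component of $Z_k\cap A_k$ that starts on the boundary arc between $x_k$ and $x_k'$ either returns to that arc or is crossing. The arc contains an odd number of points of $Z_k$, so some such component is crossing. In the limit we get an element of $\cS$ over $x$ or $x'$ with $\tau\cdot e\in\overline J$, which is impossible. Thus $\gamma(x)=\gamma(x')$, and we extend $\gamma$ by constants.
\end{proof}

\subsection{Reduction to One Dimension}
After a rotation, $\gamma$ is nonconstant on a segment $I\times\{1\}$ with endpoints in $Y$, where $I=[t_0,t_1]\subset(-1,1)$. We identify $t$ with $(t,1)$, and we write $G=\gamma_1$.

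The function $t\gamma_1+\gamma_2$ equals $u$ on $Y\cap I$ and is affine on the complementary intervals. It is thus Lipschitz, and its derivative is $G$ a.e. It follows that
\begin{equation}\label{Contact}
(\gamma(t)-\gamma(s))\cdot(s,1)=-\int_s^t(G(t)-G(q))\,dq\qquad(s,t\in I).
\end{equation}
In particular $G$ is nonconstant. Let $h$ be the Lipschitz function on $I$ that equals $v$ on $Y\cap I$ and is affine on the complementary intervals. Let $K_-$ and $K_+$ be the minimum and maximum of $-\tau_2$ over $\{(s,\tau)\in\cS:s\in I\}$.

\begin{lem}\label{Slope}
We have $K_-\le h'\le K_+$ a.e.\ in $I$.
\end{lem}
\begin{proof}
The two bounds are proved in the same way, so we treat the upper one. Let $s<t$ be points of $Y\cap I$, and apply Lemma \ref{Levels} with $e=(0,-1)$ and $J=(K_++\eta,K_++2\eta)$. Note that $\sigma_k\cdot e=\partial_1v_k$. Take crossing arcs with cost tending to $0$ that end at $s_k\to s$ and $t_k\to t$. On them $\partial_1v_k<c_k$ for large $k$.

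By the definition of $K_+$, for large $k$ no component of $Z_k\cap A_k$ that starts in $(s_k,t_k)$ is crossing. These components therefore join the points of $Z_k\cap(s_k,t_k)$ in pairs. Since they are disjoint, the intervals bounded by the pairs are nested or disjoint. Each maximal interval contains an even number of points of $Z_k$, so $\partial_1v_k\le c_k$ on the part of $[s_k,t_k]$ outside the maximal intervals. On each maximal interval we apply (\ref{Arc}) to the level curve that joins its endpoints. Summing gives
$$v_k(t_k)-v_k(s_k)\le c_k(t_k-s_k)+3\int_{Z_k\cap A_k}|d\sigma_k|.$$
Letting $k\to\infty$ and then $\eta\to0$, we get $h(t)-h(s)\le K_+(t-s)$ on $Y\cap I$, hence on $I$.
\end{proof}

\begin{lem}\label{Identity}
Let $(s,\tau)\in\cS$ with $s\in I$, and put $K=-\tau_2$. Then for all $t\in I$,
\begin{equation}\label{Key}
F(\gamma(t))-F(\gamma(s))-\tau\cdot(\gamma(t)-\gamma(s))=\int_s^t(h'(q)-K)(G(t)-G(q))\,dq.
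\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{Gamma}, $\tau=(h(s),0)-K(s,1)$. Let $\Phi(t)=h(t)G(t)-\int_{t_0}^th'G$. Using (\ref{Contact}) we compute
\begin{align*}
\tau\cdot(\gamma(t)-\gamma(s))&=h(s)(G(t)-G(s))+K\int_s^t(G(t)-G(q))\,dq,\\
\Phi(t)-\Phi(s)&=h(s)(G(t)-G(s))+\int_s^th'(q)(G(t)-G(q))\,dq.
\end{align*}
It is thus enough to show that $\psi=F\circ\gamma-\Phi$ is constant. Since $G$ is continuous, the two integrals are $o(|t-s|)$, uniformly. The subgradient inequality then gives $\psi(t)-\psi(s)\ge-o(|t-s|)$. Exchanging $s$ and $t$, we get $|\psi(t)-\psi(s)|=o(|t-s|)$ for $s,t\in Y\cap I$. On the closure of each complementary interval $\psi$ is constant. Hence $\psi'=0$ at every point of $I$.
\end{proof}

\subsection{Proof of Theorem \ref{C1}}
\begin{proof}
Choose $a<b$ in $I$ such that $G$ attains its minimum at one of these points and its maximum at the other. If the maximum is at $b$, take $(s,\tau)\in\cS$ with $s\in I$ and $K=K_+$. Otherwise take it with $K=K_-$.

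By Lemma \ref{Slope}, the right side of (\ref{Key}) is nonpositive for $t=b$ if $s\le b$, and for $t=a$ if $s\ge a$. For each such $t$, strict convexity forces $\gamma(t)=\gamma(s)$. Since $G(t)$ is an extreme value, (\ref{Contact}) shows that $G$ is constant between $s$ and $t$. The one or two intervals obtained in this way contain $s$ and cover $[a,b]$. So $G(a)=G(b)$, which contradicts that $G$ is nonconstant.
\end{proof}

\section{Proof of Theorem \ref{Counterex}}\label{CounterexProof}
In this section $p=(x,y,z)$ denotes a point in the space of gradients.

\subsection{Reduction to a Surface}
Let $P=(p,f)$ be a $C^2$ map from a surface to $\R^3\times\R$, where $p$ is an immersion with unit normal $\nu$ and negative Gauss curvature. In local coordinates let $II=\nu\cdot D^2p$. For $\sigma\in\R^3$, which we also view as a covector, put $\Lambda_\sigma(p,f)=f-\sigma\cdot p$. For symmetric $2\times 2$ matrices put $[a,b]=a_{11}b_{22}+a_{22}b_{11}-2a_{12}b_{12}$. The \emph{stress} of $P$ at a point is the vector $\sigma$ such that
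\begin{equation}\label{Stress}
\Lambda_\sigma(DP)=0,\qquad[II,\Lambda_\sigma(D^2P)]=0.
\end{equation}
The first condition determines $\sigma$ up to a multiple of $\nu$. The second determines the multiple, because $[II,II]=2\det II\ne0$. The stress is independent of the coordinates, is a smooth function of $(DP,D^2P)$, and is covariant under invertible affine maps of $\R^4$ whose linear part fixes $e_4$.

If $f=F(p)$ and $\sigma=\nabla F(p)$, then $\Lambda_\sigma(D^2P)=D^2F(Dp,Dp)$. So (\ref{Stress}) says that $\operatorname{tr}(II^{-1}D^2F)=0$ on the tangent plane, which is (\ref{EL}) for the support function of the surface. Our goal is:

\begin{prop}\label{Surface}
There are a compact set $\Sigma\subset\R^3$, a set $V\subset\Sigma$ of four non-coplanar points, and continuous maps $f:\Sigma\to\R$, $\sigma:\Sigma\to\R^3$ with the following properties.
\begin{enumerate}
\item[(a)] $\Sigma\setminus V$ is the image of a smooth immersion $p$ of negative curvature, and $\sigma\circ p$ is the stress of $(p,f\circ p)$.
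\item[(b)] $f(p')-f(p)-\sigma(p)\cdot(p'-p)>0$ for all distinct $p,p'\in\Sigma$.
\item[(c)] Near each point of $\Sigma\setminus V$ there is a smooth $\varphi$ with $D^2\varphi>0$ and $(\varphi,\nabla\varphi)=(f,\sigma)$ on $\Sigma$.
\item[(d)] The Gauss map $\nu$ is a diffeomorphism onto the complement in $S^2$ of four disjoint closed lunes $\mathcal L_v$, $v\in V$, and $p\to v$ as $\nu\to\mathcal L_v$.
\end{enumerate}
\end{prop}

The integrand will come from the next lemma, which is proved in the Appendix.

\begin{lem}\label{Extension}
Let $\Sigma\subset\R^n$ be compact, let $V\subset\Sigma$ be finite, and let $f,\sigma$ be continuous on $\Sigma$ and satisfy (b) and (c). Then there is a strictly convex $F\in C^1(\R^n)\cap C^\infty(\R^n\setminus V)$ with $D^2F>0$ off $V$ and $(F,\nabla F)=(f,\sigma)$ on $\Sigma$.
\end{lem}

\subsection{Two Sheets with Straight Edges}
For $i,j=\pm1$ let $\lambda_{ij}=1+ix+jy+ijz$. The tetrahedron $\mathcal T=\{\lambda_{ij}\ge0\}$ has vertex set $V=\{(i,j,ij)\}$. We use a single letter $a$ for the index $ij$, and define in the interior of $\mathcal T$
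$$S=\sum_a\lambda_a^{-1},\qquad F_0=-\frac2S,\qquad\pi_a=\frac1{S\lambda_a},\qquad m=\min_a\lambda_a.$$
Then $\sum\pi_a=1$, $dF_0=-2\sum\pi_a^2\,d\lambda_a$ and $F_0=-2\sum\pi_a^2\lambda_a$. With primes denoting values at $p'$, this gives
\begin{equation}\label{Bregman}
F_0(p')-F_0(p)-\nabla F_0(p)\cdot(p'-p)=2\sum_a\lambda_a'(\pi_a-\pi_a')^2.
\end{equation}
It follows that
\begin{equation}\label{Hessian}
D^2F_0=4\sum_a\lambda_a\,d\pi_a^2=\frac2S\sum_{a,b}\pi_a\pi_b\Big(\frac{d\lambda_a}{\lambda_a}-\frac{d\lambda_b}{\lambda_b}\Big)^2\ge c\,m^2\sum_a\Big(\frac{d\lambda_a}{\lambda_a}\Big)^2.
\end{equation}
For the inequality we used that $1/S\ge m/4$, that some $\pi_a\ge1/4$, that every $\pi_b\ge m/16$, and that $\sum d\lambda_a=0$.

On the square $Q=[-1,1]^2$ let $A=1-x^2$, $B=1-y^2$ and $h=B-A$. Write $z=xy+AB\omega$. Then
$$\lambda_{ij}=(1+ix)(1+jy)\big(1+ij\,\omega(1-ix)(1-jy)\big).$$
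So on $Q\times\{|\omega|\le1/8\}$, the functions $ABS$ and $\pi_a$ are smooth in $(x,y,\omega)$ up to the boundary. Moreover $ABS>0$, $m$ is comparable to $AB$, and $\pi_{ij}$ is comparable to $(1-ix)(1-jy)$.

For small $\delta>0$ our two sheets are $p_\pm=(x,y,\psi_\pm)$, where
$$\psi_\pm=xy\pm\delta ABh.$$
They have negative curvature, share four edges of $\mathcal T$, and cross over the diagonals of $Q$. Let $\mathcal G$ be the group generated by $(x,y,z)\mapsto(y,x,z)$ and $(x,y,z)\mapsto(-x,y,-z)$. Both generators preserve $F_0$ and exchange the sheets.

For a function $F$, the stress of $(p_\pm,F\circ p_\pm)$ is $dF+\cE_\pm(F)\,d(z-\psi_\pm)$, where
$$\cE_\pm(F)=\tfrac12\psi_\pm^{kl}(F\circ p_\pm)_{kl}-F_z\circ p_\pm=\tfrac12\psi_\pm^{kl}D^2F(\partial_kp_\pm,\partial_lp_\pm)$$
and $(\psi_\pm^{kl})=(D^2\psi_\pm)^{-1}$. If $F$ is $\mathcal G$-invariant, then
\begin{equation}\label{Symmetry}
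\cE_-(F)(x,y)=\cE_+(F)(y,x)=-\cE_+(F)(-x,y).
\end{equation}

\begin{lem}\label{Defect}
We have $\cE_+(F_0)=\delta^2AB\,e_0$, where $e_0$ is smooth in $(x,y,\delta)$ for $(x,y)\in Q$ and $|\delta|$ small, and vanishes at the corners of $Q$.
\end{lem}
\begin{proof}
By (\ref{Hessian}), $\cE_+(F_0)=2\psi_+^{kl}\sum_a\lambda_a\partial_k\pi_a\partial_l\pi_a$, which is smooth on $Q$. Along a side $y=\pm1$, for each $a$ either $\lambda_a\equiv0$ or $\pi_a\equiv0$. Also $\psi_+^{yy}=0$ there. So $\cE_+(F_0)$ vanishes on these sides, and likewise on the other two.

Next, with $w=z-xy$, expanding $S$ gives
$$2F_0=-AB-4xy\,w+\Big(1+\frac{4x^2}A+\frac{4y^2}B\Big)w^2+O(w^3).$$
For $\zeta=ABh=AB^2-A^2B$ we obtain
$$2\cE_+(F_0)=-\delta(J_x+J_y)\zeta+O(\delta^2),\qquad J_x=A\partial_x^2+4x\partial_x+3+\frac{8x^2}A,$$
with $J_y$ defined symmetrically. Since $J_xA=A$ and $J_xA^2=-A^2$, we have $(J_x+J_y)\zeta=0$. This proves the factorization.

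Near the corner $(i,j)$ let $a=(-i,-j)$. Adding the affine function $2\lambda_a$ to $F_0$ does not change $\cE_+$. We have $F_0+2\lambda_a=2\lambda_a(1-\pi_a)=AB\,\Phi(x,y,\omega)$, where $\Phi$ is smooth and vanishes at the corner for all $\omega$. Expand in $(x,y)$ about the corner, where $h=0$. In $D^2(AB\,\Phi(x,y,\delta h))$ and in $\Phi_\omega(x,y,\delta h)$ there is no constant term, and the terms of order $l$ have degree at most $l-1$ in $\delta$. In $(D^2\psi_+)^{-1}$ the terms of order $l$ have degree at most $l$ in $\delta$. So the second order terms of $\cE_+(F_0)$ are affine in $\delta$. They are also $O(\delta^2)$, so they vanish.
\end{proof}

\begin{lem}\label{Correction}
For small $\delta$ there is a smooth $\mathcal G$-invariant $G$ in the interior of $\mathcal T$ such that $F_1=F_0+G$ satisfies $\cE_\pm(F_1)=0$ and $D^2F_1\ge\frac12D^2F_0$. Moreover $|G|+|\nabla G|\le CAB$, and the functions $G\circ p_\pm$ lie in $C^2(Q)$ and vanish near the open sides of $Q$.
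\end{lem}
\begin{proof}
Let $\xi=\operatorname{artanh}x$ and $\eta=\operatorname{artanh}y$. Let $\mathcal B$ be the class of functions whose derivatives in $(\xi,\eta)$ of each order $\ge0$ are bounded uniformly in $\delta$. Put $R=A+B$ and
$$\theta=\frac hR=\frac{\sinh(\xi+\eta)\sinh(\xi-\eta)}{1+\cosh(\xi+\eta)\cosh(\xi-\eta)}.$$
This is $\tanh(\xi+\eta)\tanh(\xi-\eta)$ times an invertible element of $\mathcal B$. So any element of $\mathcal B$ that vanishes on both diagonals lies in $\theta\mathcal B$. By Lemma \ref{Defect}, $\cE_+(F_0)=\delta^2ABR\,e_1$ with $e_1\in\mathcal B$. Fix an even cutoff $\chi$ that equals $1$ on $[-\frac12,\frac12]$ and is supported in $(-1,1)$.

We first remove the error on the diagonals, using
$$G_1=\delta^2(AB)^2R\,g\,\theta^2\chi(2\theta)\chi(8\omega),\qquad g\in\mathcal B.$$
Since $\psi_\pm^{xx}/A$ and $\psi_\pm^{yy}/B$ are smooth on $Q$, we have $\cE_\pm(G_1)\in\delta^2ABR\,\mathcal B$. On $\{x=y\}$,
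$$\cE_+(G_1)=\delta^2ABR\,g\,x^2(\psi_+^{xx}-2\psi_+^{xy}+\psi_+^{yy}),$$
where the last factor is even in $x$ and equals $-2+O(\delta)$. By (\ref{Symmetry}), $e_1(x,x)$ is even and vanishes at $0$. So the condition $\cE_+(F_0+G_1)=0$ on this diagonal determines $g$ there as a smooth even function of $\xi$ with bounded derivatives. We extend $g$ radially in the $(\xi,\eta)$-plane. Then $G_1$ is invariant, and by (\ref{Symmetry}) both errors vanish on both diagonals. Thus
$$\cE_\pm(F_0+G_1)=\delta^2ABR\,\theta\,e_\pm,\qquad e_\pm\in\mathcal B.$$
By (\ref{Symmetry}) again, $e_++e_-$ vanishes on the diagonals. Hence $H_0=(e_+-e_-)/2$ and $H_1=(e_++e_-)/(2\theta)$ lie in $\mathcal B$. In the variable $\varrho=\omega/(\delta R)$ the sheets are $\{\varrho=\pm\theta\}$. The invariant function
$$G_2=\tfrac12\delta^3(AB)^2R^2(\varrho^2-\theta^2)(H_0+H_1\varrho)\chi(\varrho/4)$$
vanishes on them, so $\cE_\pm(G_2)=-\partial_zG_2=-\delta^2ABR\,\theta\,e_\pm$. We take $G=G_1+G_2$.

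The function $G/(AB)^2$ is supported in $\{|\omega|\le1/8\}$, and its $C^2$ norm in $(\xi,\eta,\omega)$ is $O(\delta)$. Each of $1\pm x$, $1\pm y$ is the average of two of the $\lambda_a$, and $4AB\omega=\lambda_{++}\lambda_{--}-\lambda_{+-}\lambda_{-+}$. Hence on this region the first and second derivatives in $p$ of $\xi,\eta,\omega$ and $\log AB$ are bounded with respect to the metric $\sum(d\lambda_a/\lambda_a)^2$. This gives the bound on $\nabla G$, and also $\pm D^2G\le C\delta m^2\sum(d\lambda_a/\lambda_a)^2$. The Hessian bound now follows from (\ref{Hessian}). Finally $G\circ p_\pm=G_1\circ p_\pm$, which has the stated properties.
\end{proof}

We fix a small $\delta$, and allow constants to depend on it. The maps $P_\pm=(p_\pm,F_1\circ p_\pm)$ are $C^2$ on $Q$ and smooth away from the corners. Their stresses $\sigma_\pm=\nabla F_1\circ p_\pm$ are continuous on $Q$, and they agree at the corners.

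\subsection{Bending the Edges}
Let $\overline M$ be the sphere made of two copies of $Q$ glued along $\partial Q$, and let $M$ be $\overline M$ minus the corners. We regard $P_\pm$ as one map $P$ on $\overline M$. We call two points of $\overline M$ \emph{separate} if they are different and do not lie over the same point of a diagonal.

By symmetry it is enough to describe the edge $y=1$. We put $t=1-y$ and parametrize both sheets by $(x,t)$. We first state the condition that will allow us to round an edge. Consider any two sheets that agree at $t=0$, with stresses $\sigma_\pm$, and let $T_\pm=\partial_tP_\pm(x,0)$. Suppose that $P_x,T_+,T_-,e_4$ form a basis. Along the edge define $a_\pm,K,N,L,n_\pm,\bar n$ by
\begin{equation}\label{Crease}
\begin{gathered}
P_{xx}=-N+Ke_4\pmod{P_x},\qquad N=a_+T_++a_-T_-,\\
L=a_+T_+-a_-T_-,\qquad n_\pm=\Lambda_{\sigma_\pm}(N),\qquad\bar n=\tfrac12(n_++n_-).
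\end{gathered}
\end{equation}
We call the edge \emph{admissible} if for $|x|<1$
$$a_\pm>0,\qquad0<2\bar n<K,\qquad|n_+-n_-|\le\bar n/5.$$
On an admissible edge we define a third stress $\sigma_*$ by
\begin{equation}\label{Star}
\Lambda_{\sigma_*}(P_x)=0,\qquad\Lambda_{\sigma_*}(N)=K-\tfrac12\bar n,\qquad\Lambda_{\sigma_*}(L)=\tfrac12(n_--n_+).
\end{equation}

\vspace{2mm}
{\bf The Straight Edge.} We use the coordinates $(x,t,q,f)$ on $\R^4$, where $q=x-z$, so that $\lambda_{\pm,-}=t\pm q$. Let
$$W(\mu)=(0,1,\mu,\mu^2-1),\qquad\sigma^{\mu}=-(1+\mu^2)\,dt+2\mu\,dq,\qquad d=2\delta A^2.$$
Then $\Lambda_{\sigma^\mu}(W(\mu'))=(\mu-\mu')^2$. On the edge we have $P=(x,0,0,0)$, and on the sheet $\pm$ we find there
$$\pi_{--}=1-\pi_{+-}=\tfrac12(1+x\pm d),\qquad T_\pm=W(x\pm d),\qquad\sigma_\pm=\sigma^{x\pm d}.$$
We will bend the edge so that $P_{xx}$ is close to a positive multiple of
$$U(x)=-W(x)+(2A+d^2)e_4.$$
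If we put $U$ in place of $P_{xx}$ in (\ref{Crease}), we get the admissible values $a_\pm=\frac12$, $K=2A+2d^2$, $n_\pm=2d^2$, and
\begin{equation}\label{Star0}
\sigma_*=\sigma^x-2A\,dt=\tfrac12(\sigma_++\sigma_-)-(2A-d^2)\,dt.
\end{equation}
We take (\ref{Star0}) as the definition of $\sigma_*$ on the straight edge. At the ends of the edge it tends to the stress at the corner.

\begin{lem}\label{Weight}
Let $\kappa=\exp(-2\delta^{-2}A^{-3})$. For $x,x'\in[-1,1]$ and $\alpha\in\{+,-,*\}$,
$$\int_x^{x'}\kappa(r)\Lambda_{\sigma_\alpha(x,0)}(U(r))(x'-r)\,dr\ge\delta^2\int_x^{x'}\kappa(r)A(r)^4(x'-r)\,dr.$$
\end{lem}
\begin{proof}
We compute
$$\Lambda_{\sigma_*(x,0)}(U(r))=4\delta^2A(r)^4+(x-r)^2+4r(x-r).$$
Replacing $\sigma_*$ by $\sigma_\pm$ adds $2A(x)\pm2d(x)(r-x)-d(x)^2\ge0$, so we may take $\alpha=*$. Since $4r\kappa=-\frac13\delta^2A^4\kappa'$, integration by parts gives
$$\int_x^{x'}4r\kappa\,(x-r)(x'-r)\,dr=\frac{\delta^2}3\int_x^{x'}\kappa\Big[A^4(r-x)-\big(A^4+8rA^3(x-r)\big)(x'-r)\Big]dr.$$
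The first term in the bracket has a nonnegative integral. To absorb the second, use $A^4+8A^3|x-r|\le5A^4+4(x-r)^2$.
\end{proof}

Let $X,X'\in\overline M$, and let $\sigma_\alpha$ be a stress at $X$. Here $\alpha$ is the sign of the sheet of $X$, and it can be any of $+,-,*$ if $X$ is on an open edge. Let $\alpha'$ be the sign of a sheet containing $X'$. The \emph{excess} is
$$\cD=\Lambda_{\sigma_\alpha(X)}(P(X')-P(X)).$$
We write $X=(x,t)$, $X'=(x',t')$, $\Delta x=x'-x$ and $\Delta t=t'-t$. We put $\hat t=t'$ if $\alpha\ne\alpha'$, and $\hat t=0$ otherwise.

For the straight configuration, Lemma \ref{Correction}, (\ref{Bregman}), (\ref{Hessian}) and the concavity of $m$ give
\begin{equation}\label{Lower}
\cD\ge\sum_a\lambda_a'(\pi_a-\pi_a')^2,\qquad\cD\ge c(m+m')^2|p-p'|^2\qquad(\alpha=\pm).
\end{equation}
By (\ref{Star0}), the excess for $\alpha=*$ is at least $At'$ plus the average of the excesses for $\alpha=\pm$. It follows that $\cD\ge0$, and that $\cD>0$ for separate points that do not lie on a common closed edge. We also have, for some $c>0$,
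\begin{equation}\label{LowerEdge}
\cD\ge cA(x)^4(\Delta t^2+\hat t)\qquad\text{if }|\Delta x|,\,t,\,t'\le cA(x)^3.
\end{equation}
Indeed, along the segment $[p,p']$ we have $m\ge cA(x)\lambda_{\pm,-}$, so (\ref{Hessian}) gives the term $\Delta t^2$. If $\alpha=-\alpha'$, then $|\pi_{\pm,-}-\pi'_{\pm,-}|\ge d/2$, so (\ref{Lower}) gives the term $\hat t$. For $\alpha=*$ this term comes from $At'$.

\vspace{2mm}
{\bf The Deformation.} Define $\Gamma:[-1,1]\to\R^4$ by $\Gamma''=\kappa U$ and $\Gamma(\pm1)=0$, and transport it to the other edges by $\mathcal G$. Near the corner $(-1,1)$ put $s=1+x$ and write $\Gamma=s\Gamma'(-1)+\Gamma_0(s)$, where $\Gamma_0$ vanishes to infinite order at $0$.

Let $\Gamma_1:Q\to\R^4$ be smooth, equivariant, and zero near the open diagonals, and let it equal $\Gamma_0(s)\chi(2t/s)$ plus its mirror image near this corner. On the two edges at a vertex, $\Gamma-\Gamma_1$ is linear near the vertex. So there is a smooth equivariant $Z:\R^3\to\R^4$ that equals $\Gamma-\Gamma_1$ on the four edges, is affine near each vertex, and vanishes near $0$. For small $\eps>0$ let $\Theta_\eps(p,f)=(p,f)+\eps Z(p)$, and consider the sheets $\Theta_\eps(P_\pm+\eps\Gamma_1)$.

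We must restore the compatibility of the two sheets where they cross. Near the open diagonals they lie on $\Theta_\eps(\operatorname{graph}F_1)$. For a function $F$, write $\Theta_\eps(\operatorname{graph}F)=\operatorname{graph}F^\eps$. Pulled back to the old coordinates, the stress of $\Theta_\eps(p_\pm,F\circ p_\pm)$ minus $dF^\eps$ has the form $\cE^\eps_\pm(F)\,d(z-\psi_\pm)$. The operators $\cE_\pm^\eps$ are affine in $F$ and smooth in $\eps$. They reduce to $\cE_\pm$ at $\eps=0$, and they satisfy (\ref{Symmetry}).

The errors $\cE^\eps_\pm(F_1)$ vanish near the origin and near the corners, where $\Theta_\eps$ is affine. Near the remaining compact part of the diagonals they are $O(\eps)$ with all derivatives. There we repeat the two corrections of Lemma \ref{Correction}. An invariant multiple of $h^2$ removes the errors on the diagonals. A multiple of $(z-\psi_+)(z-\psi_-)$ then removes them in a neighborhood of the diagonals. Both corrections are smooth in $\eps$ and vanish for $\eps=0$. Only the first changes the sheets, and we cut it off away from $\partial Q$.

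We call the result $P^\eps$, and denote its stresses and excess by $\sigma_\alpha^\eps$ and $\cD^\eps$. We have arranged the following.
\begin{enumerate}
\item[(P1)] $Y=P^\eps-P$ is smooth in $(x,y,\eps)$ on each closed square, is $O(\eps)$, and equals $\eps\Gamma+O(\eps^2)$ on the edge, with all derivatives.
\item[(P2)] Near each corner, $P^\eps$ is an affine image of $P+\eps\Gamma_1$.
\item[(P3)] Near the image of each point of the open diagonals, in a ball of radius independent of $\eps$, one smooth function with positive Hessian has the values and stresses of both sheets as its $1$-jet.
\end{enumerate}

\begin{lem}\label{Bending}
For small $\eps$, both closed sheets of $P^\eps$ have negative curvature, the edges are admissible, and $\sigma_*^\eps$ tends to the corner stress at the ends of each edge. We have $\cD^\eps>0$ for all separate $X,X'\in\overline M$ and all $\alpha$. On each closed sheet, $\Lambda_{\sigma_\pm^\eps}(D^2P_\pm^\eps)$ is positive definite away from the corners.
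\end{lem}
\begin{proof}
The curvature is negative by (P1). On compact parts of the open edge, the numbers in (\ref{Crease}) divided by $\eps\kappa$ are within $O(\eps)$ of the values computed for $U$. Near a corner we undo the affine map in (P2). Then $T_\pm$ are unchanged and $P^\eps_{xx}=\eps\kappa U$, while $P_x$ and $\sigma_\pm$ change by $O(\eps\kappa)$. Thus $n_\pm=\eps\kappa(2d^2+O(\eps\kappa))$ and $\sigma_*^\eps-\sigma_*=O(\eps\kappa/d)$. This proves the first sentence of the lemma.

We next expand the excess. Suppose that $|\sigma^\eps_\alpha-\sigma_\alpha|(X)\le k\le1$, and that $\|Y_\pm\|_{C^3}\le k$ on a rectangle containing $X,X',(x,0),(x',0)$. We claim that
\begin{equation}\label{Expansion}
\begin{gathered}
\cD^\eps=\cD+\int_x^{x'}\Lambda_{\sigma_\alpha(x,0)}(Y_{xx}(r,0))(x'-r)\,dr+O(k\,\mathrm{Err}),\\
\mathrm{Err}=|\Delta x\,\Delta t|+\Delta t^2+(t+t'+k)\Delta x^2+\hat t.
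\end{gathered}
\end{equation}
Indeed, with the stresses frozen at $X$, the difference $\cD^\eps-\cD$ is the increment from $X$ to $X'$ of
$$\phi_\pm=\Lambda_{\sigma_\alpha^\eps}(Y_\pm)-(\sigma_\alpha^\eps-\sigma_\alpha)\cdot p_\pm.$$
These two functions are $O(k)$ in $C^3$ and agree at $t=0$. If $\alpha=\pm$ then $D\phi_\alpha(X)=0$. If $\alpha=*$ then $t=0$ and $\partial_x\phi_\pm(X)=0$. Taylor's formula gives (\ref{Expansion}), since $p_{xx}=0$ on the edge and $\sigma_\alpha^\eps(X)=\sigma_\alpha(x,0)+O(k+t)$.

There is one exceptional situation, where $\alpha=*$ and $X$ lies on an adjacent edge, close to the corner. For the values of $k$ used below, the first paragraph and (P2) give $\sigma_*-\sigma_+=O(t)$ and $(\sigma^\eps_*-\sigma_*)-(\sigma^\eps_+-\sigma_+)=O(kt)$ at $X$. Comparing with $\alpha=+$, we see that (\ref{Expansion}) then holds with $t$ added to $\mathrm{Err}$.

By compactness it suffices to prove that $\cD^\eps>0$, for small $\eps$, in a neighborhood of each pair $(X_0,X_0')\in\overline M\times\overline M$. This is clear if $\cD>0$ at that pair. Four cases remain.

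\emph{Case 1: $X_0\ne X_0'$ lie on one closed edge.} Take $k=C\eps$. By Lemma \ref{Weight} and (P1), the integral in (\ref{Expansion}) is at least $c\eps$. Also $\cD\ge0$, and $\mathrm{Err}$ is as small as we like.

\emph{Case 2: $X_0=X_0'$ lies on an open edge.} Take $k=C\eps$. The integral is at least $c\eps\Delta x^2$. With (\ref{LowerEdge}) this absorbs the error, and $\cD^\eps\ge c(\eps\Delta x^2+\Delta t^2+\hat t)$.

\emph{Case 3: $X_0,X_0'$ are interior and not separate.} On a diagonal we use (P3). Elsewhere we use that $\Lambda_{\sigma_\pm}(D^2P_\pm)$ is positive definite and that $Y$ is small in $C^2$.

\emph{Case 4: $X_0=X_0'$ is the corner $(-1,1)$.} By (P2) we may take $Y=\eps\Gamma_1$. Let $\rho=\max\{s,s',t,t'\}$, which is small. By symmetry we may assume that $\rho=\max\{s,s'\}$. For some fixed integer $j\geq 0$ we can take $k=\eps\kappa(\rho-1)\rho^{-j}$, and this is smaller than any given power of $\rho$. On $[\rho-1-\rho^4,\rho-1]$ the weight $\kappa$ is comparable to $\kappa(\rho-1)$. The overlap of this interval with the interval of integration has length at least $\rho^3|\Delta x|$. So by Lemma \ref{Weight}, the integral in (\ref{Expansion}) is at least $ck\rho^{j+10}\Delta x^2$. Let $J=j+20$.

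Suppose first that $t+t'\le\rho^J$. If $|\Delta x|\ge\rho^4$, the integral is at least $ck\rho^{J-2}$, while $\mathrm{Err}\le C\rho^J$. If $|\Delta x|<\rho^4$, then (\ref{LowerEdge}) applies. Using $|\Delta x\,\Delta t|\le\rho^J\Delta x^2+\rho^{-J}\Delta t^2$, we get
$$\cD^\eps\ge c\rho^4(\Delta t^2+\hat t)+ck\rho^{j+10}\Delta x^2.$$

Suppose now that $t+t'>\rho^J$. We claim that $\cD\ge\rho^{4J}|p-p'|^2$, where $p,p'$ are the undeformed points. If $\max\{st,s't'\}\ge\rho^{J+2}$, this follows from the second bound in (\ref{Lower}). Otherwise one point has first coordinate $\rho$ and second coordinate at most $\rho^{J+1}$, in the coordinates $(s,t)$. The other has second coordinate at least $\rho^J/2$ and first coordinate at most $2\rho^2$. Near this corner $\lambda_{++},\pi_{--}$ are comparable to $s$, and $\lambda_{--},\pi_{++}$ are comparable to $t$. So the first bound in (\ref{Lower}) gives $\cD\ge c(t'\rho^2+s'\rho^{2J})\ge c\rho^{3J}$, which proves the claim.

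Since $|\cD^\eps-\cD|\le Ck$, we are done if $|p-p'|\ge\rho^{2J}$. If not, then $s,s'\ge\rho/2$ and $t,t'\ge\rho^J/3$, so $\alpha\ne*$. For $\alpha=\alpha'$ we have $|\cD^\eps-\cD|\le Ck|p-p'|^2$, which suffices. For $\alpha\ne\alpha'$ we have $|\psi_+-\psi_-|(X)\le C\rho^{2J}$, hence $|s-t|\le C\rho^{J-1}$. Then $Y$ vanishes near both points, and $\cD^\eps=\cD>0$.

Finally, the estimates in Cases 2--4 are quadratic in $|X-X'|$ as $X'$ tends to a fixed $X\in M$ within one sheet. This gives the positive definiteness.
\end{proof}

\subsection{Rounding the Edges}
We fix a small $\eps$ and drop it from the notation. Near an open edge we use a signed coordinate $t$, in terms of which the old coordinate on the sheet $\pm$ is $\pm2a_\pm(x)t$. Extending both sheets smoothly across $t=0$, we can write
$$P=P_0(x,t)+|t|N(x,t),$$
where $P_0$ and $N$ are smooth, $\partial_tP_0(x,0)=L$, and $N(x,0)$ is the vector in (\ref{Crease}).

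\vspace{2mm}
{\bf The Profile.} For each $x$, let $n_0(\mu)$ be the piecewise affine function on $[-1,1]$ with values $n_-$, $K-\bar n$, $n_+$ at $-1,0,1$. Its mean is $K/2$. For a function $n$ with the same mean and end values, put $\phi(x,\mu)=\int_{-1}^\mu(K-2n)$, which vanishes at $\mu=\pm1$. Define $\hat\sigma(x,\mu)$ by
$$\Lambda_{\hat\sigma}(P_x)=0,\qquad\Lambda_{\hat\sigma}(N)=n,\qquad\Lambda_{\hat\sigma}(L)=-\mu n-\phi.$$
Then $\hat\sigma(x,\pm1)=\sigma_\pm$. For $n=n_0$, the $\mu$-derivative of $-\mu n-\phi$ is $-\bar n$. So $\hat\sigma$ traces two segments, and by (\ref{Star}) they meet in the interior of the triangle with vertices $\sigma_+,\sigma_-,\sigma_*$.

We obtain a smooth $n(x,\mu)$ by modifying $n_0$ near $\{\mu=0\}$, preserving the mean for each $x$. We make the change so small that $\hat\sigma$ stays in the closed triangle and
\begin{equation}\label{Close}
|n-n_1|\le\bar n/6,\qquad\text{where }n_1=\bar n+(K-2\bar n)(1-|\mu|).
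\end{equation}
This is possible because $|n_0-n_1|\le\bar n/10$. Note that $K-n>0$.

Fix a smooth even $\Psi$ with $\Psi(\tau)=|\tau|$ for $|\tau|\ge1$ and $\Psi''>0$ on $(-1,1)$. We claim that for all real $\tau,\tau'$,
\begin{equation}\label{Profile}
\int_\tau^{\tau'}\big[K-2n(\Psi'(s))+n(\Psi'(\tau))\big]\Psi''(s)(\tau'-s)\,ds\ge\frac{\bar n}2\int_\tau^{\tau'}\Psi''(s)(\tau'-s)\,ds.
\end{equation}
By (\ref{Close}) the bracket is at least $\bar n/2+(K-2\bar n)(2|\Psi'(s)|-|\Psi'(\tau)|)$. The claim follows, since integration by parts and the evenness of $\Psi$ give
$$\int_\tau^{\tau'}(2|\Psi'(s)|-|\Psi'(\tau)|)\Psi''(s)(\tau'-s)\,ds=\int_{|\tau|}^{|\tau'|}(\Psi'(s)-\Psi'(|\tau|))\Psi'(s)\,ds\ge0.$$

Let $\Phi(x,\tau)=\int_0^\tau\phi(x,\Psi'(s))\,ds$. Fix a smooth cutoff $\beta$ on $M$ that equals $1$ near the open edge. We take its support in a thin neighborhood of that edge, which avoids the diagonals and the corresponding neighborhoods of the other edges. For a small smooth $r(x)>0$ define
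$$P^r=P_0+r\Psi(t/r)N+r\Phi(x,t/r)\,\beta\,e_4.$$
We measure $r$ by the function $\|r\|=r+|r'|+|r''|+r'^2/r$. It can be made smaller than any given positive continuous function on $(-1,1)$: take for $r$ the square of a locally finite sum of bump functions with small coefficients. Outside the strip $\{|t|<r\}$, the map $P^r$ differs from $P$ only by $r\Phi(x,\pm1)\beta e_4$, which is locally small in $C^2$.

\begin{lem}\label{Rounding}
Let $|x_0|<1$. Suppose that $X,X'\to(x_0,0)$, and that $\|r\|\to0$ uniformly near $x_0$. Then eventually $p^r$ is an immersion of negative curvature at $X$, its stress is $\sigma^r(X)=\hat\sigma(x_0,\Psi'(t/r))+o(1)$, and for some $c>0$
$$\Lambda_{\sigma^r(X)}(P^r(X')-P^r(X))\ge c|X-X'|^2.$$
\end{lem}
\begin{proof}
We argue along sequences, and pass to subsequences freely. Put $\tau=t/r$, $\mu=\Psi'(\tau)$, $w=\Psi''(\tau)/r$ and $\vartheta=dt-\tau r'dx$. Differentiating gives
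\begin{gather*}
P_x^r=P_x(x_0,0)+o(1),\qquad P^r_t=L+\mu N+\phi\,e_4+o(1),\\
D^2P^r=w\,\big(N+(K-2n)e_4\big)\,\vartheta\otimes\vartheta+\mathcal R(\mu)+o(1).
\end{gather*}
Here $\mathcal R$ is continuous on $[-1,1]$, its $xx$ entry is $P_{xx}(x_0,0)$, and $\mathcal R(\pm1)=D^2P_\pm(x_0,0)$. In particular $p^r$ is an immersion. Choose its normal so that $b=\nu\cdot N>0$, where we use the first three components of $N$. Then $b$ is bounded below.

Define $\tilde\sigma$ by $\Lambda_{\tilde\sigma}(DP^r)=0$ and $\Lambda_{\tilde\sigma}(N)=n$ at $X$, so that $\tilde\sigma=\hat\sigma+o(1)$. By (\ref{Crease}),
$$II=wb\,\vartheta\otimes\vartheta+R_1,\qquad\Lambda_{\tilde\sigma}(D^2P^r)=w(K-n)\,\vartheta\otimes\vartheta+R_2,$$
where $R_1,R_2$ are bounded and have $xx$ entries $-b+o(1)$ and $K-n+o(1)$. Therefore
$$\det II=-w(b^2+o(1))+\det R_1,\qquad[II,\Lambda_{\tilde\sigma}(D^2P^r)]=o(w)+[R_1,R_2].$$
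Either $w\to\infty$, or $w$ stays bounded. In the second case $\mu\to\pm1$. Then $\det R_1$ has a negative limit and $[R_1,R_2]\to0$, by (\ref{Stress}) for $P_\pm$. In both cases $\det II\le-c(1+w)$ and the bracket is $o(1+w)$. Hence $\sigma^r=\tilde\sigma+o(1)$.

Let $g=\Lambda_{\sigma^r(X)}\circ P^r$. Since $Dg(X)=0$, the excess equals
$$\int_t^{t'}g_{tt}(x,s)(t'-s)\,ds+\Delta x\int_t^{t'}g_{xt}(x,s)\,ds+\int_x^{x'}g_{xx}(s,t')(x'-s)\,ds.$$
Put $\tau'=t'/r(x)$ and $\bar w=\int_0^1(1-a)\,w(x,t+a\Delta t)\,da$. We first estimate the terms that contain $w$. In the first integral they contribute at least $c\bar w\Delta t^2$, by (\ref{Profile}). In the second they are bounded by $C|r'||\Psi'(\tau')-\Psi'(\tau)||\Delta x|$. Since $\Psi$ is convex with bounded second derivative,
$$|\Psi'(\tau')-\Psi'(\tau)|^2\le C\int_\tau^{\tau'}\Psi''(s)(\tau'-s)\,ds=C\bar w\Delta t^2/r.$$
As $r'^2/r\to0$, this contribution is $o(\bar w\Delta t^2+\Delta x^2)$. In the third integral they are $o(\Delta x^2)$.

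The remaining terms add up to at least $c\Delta x^2-C\Delta t^2$, because $K-n>0$. This finishes the proof if $\bar w\to\infty$. If $\bar w$ stays bounded, then for each $a<1$
$$|\mu(x,t+a\Delta t)-\mu(X)|\le\bar w|\Delta t|/(1-a)\to0.$$
The limit of $\mu(X)$ must be $\pm1$, since otherwise $\bar w\to\infty$ by Fatou's lemma. By dominated convergence, the remaining terms then equal
$$\tfrac12\Lambda_{\sigma_\pm}(D^2P_\pm)(x_0,0)(X'-X,X'-X)+o(|X'-X|^2).$$
This quadratic form is positive definite by Lemma \ref{Bending}.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{Surface}}]
We round all four edges, and let $\Sigma=p^r(\overline M)$.

\emph{Properties (a)--(c).} Cover $M$ by a locally finite family of open sets $O_i'\Subset O_i\Subset M$ with the following property. If $\|r\|$ is small enough on the relevant compact interval, then $P^r$ has negative curvature in $O_i$ and positive excess for separate pairs in $O_i$. We require that any two points over the same point of a diagonal lie in a common $O_i'$. Such sets exist by Lemma \ref{Rounding} at the edges, by (P3) at the diagonals, and by Lemma \ref{Bending} elsewhere.

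Consider the pairs of different points of $\overline M$ that lie in no common $O_i'$. By Lemma \ref{Bending} and compactness, their excess before rounding is at least $\max\{b(X),b(X')\}$, for a continuous $b$ that is positive on $M$ and zero at the corners. The excess is affine in the stress, so at an edge point this bound holds for the whole triangle of stresses.

Let $\bar X=(x,0)$ if $X$ is in a strip, and $\bar X=X$ otherwise. By Lemma \ref{Rounding} we can choose $r$ so that $P^r(X)$ is within $cb(\bar X)$ of $P(\bar X)$, and $\sigma^r(X)$ is within $cb(\bar X)$ of the convex hull of the stresses at $\bar X$, for a small fixed $c$. We can also ensure that $\bar X\in O_i'$ implies $X\in O_i$. All these requirements on $\|r\|$ are locally finite in $x$. Then $P^r$ and $\sigma^r$ are continuous on $\overline M$, and the excess is positive for all separate pairs. (For two corners it has not changed.)

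If $p^r(X)=p^r(X')$, then the excesses of $(X,X')$ and $(X',X)$ add up to zero. So separate points have different images. By (P3), $f$ and $\sigma$ are thus well defined and continuous on $\Sigma$, and (a) and (b) hold. At the crossings, (c) is (P3). Near any other point of $\Sigma\setminus V$, the set $\Sigma$ is an embedded surface on which $\Lambda_\sigma(D^2P^r)$ is positive definite. There we take any smooth function with the given $1$-jet, and add a large multiple of the squared distance to $\Sigma$.

\emph{Property (d).} Orient $M$ so that $\nu$ points up on the sheet $+$ and down on the sheet $-$. The sheet $+$ is the lower one near the edges $y=\pm1$, and the upper one near $x=\pm1$. So this orientation extends across the strips, with $\nu\cdot N>0$ in the first two strips and $\nu\cdot N<0$ in the other two. In a strip, $\nu$ is orthogonal to the bent edge up to an error that we can make small, and make tend to $0$ at the corners, by the choice of $r$. At a corner, the direction of $N$ tends to that of the adjacent edge. Hence all limits of $\nu$ at the corner $(i,j)$ lie on the boundary of the lune
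$$\mathcal L_{ij}=\{\nu\in S^2:\ i\,\nu\cdot p_x\ge0,\ j\,\nu\cdot p_y\le0\}.$$
Here $p_x=(1,0,j)+O(\eps)$ and $p_y=(0,1,i)+O(\eps)$ are the tangents to the bent edges at that corner.

For small $\eps$ the lunes are disjoint. For opposite corners this is already true when $\eps=0$. For adjacent corners it suffices by symmetry to consider $(\pm1,1)$. Since $\kappa$ is even, $p_x(1,1)-p_x(-1,1)=\eps(\int\kappa)(0,1,0)$. So a common point of the two lunes has $\nu_2\ge0$. A limit of such points as $\eps\to0$ would also satisfy $\nu_1+\nu_3=0$ and $\nu_2\le-|\nu_3|$, which is impossible for a unit vector.

The Gauss map is a local diffeomorphism, and it is proper over $S^2\setminus\bigcup\partial\mathcal L_{ij}$. So the number of preimages is constant on each open lune, and on the connected set $\Omega=S^2\setminus\bigcup\mathcal L_{ij}$. In the strips, $\nu$ is nearly orthogonal to one of $(1,0,\pm1)$, $(0,1,\pm1)$. Outside the strips it is $C^1$-close to $\pm(-y,-x,1)/\sqrt{1+x^2+y^2}$. Hence the interior point $(i,-j,0)/\sqrt2$ of $\mathcal L_{ij}$ has no preimage, and $(0,0,1)\in\Omega$ has exactly one.

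Being open, the image of $\nu$ misses the closed lunes. So $\nu$ is a diffeomorphism onto $\Omega$. If $\nu(X)\to\mathcal L_{ij}$, then $X$ leaves every compact subset of $M$. Since the lunes are disjoint, $X$ tends to the corner $(i,j)$.
\end{proof}

\subsection{Proof of Theorem \ref{Counterex}}
\begin{proof}
Let $n=3$, and let $F$ be given by Proposition \ref{Surface} and Lemma \ref{Extension}. Let $g$ be the zero-homogeneous map that equals $p\circ\nu^{-1}$ on $\Omega$ and equals $v$ on $\mathcal L_v$. By (d), $g$ is continuous on $\R^3\setminus\{0\}$. Put $u(\mathbf x)=\mathbf x\cdot g(\mathbf x)$.

Since $\nu\cdot dp=0$, we have $\nabla u=g$ away from the eight half-planes that bound the cones over the lunes. So $u$ is Lipschitz and is $C^1$ away from $0$, and it is not linear. On $\Omega$, the Hessian $D^2u$ vanishes in the radial direction and equals $-II^{-1}$ on the tangent plane of $\Sigma$. By (\ref{Stress}), equation (\ref{EL}) holds classically in the cone over $\Omega$. It holds trivially in the cones over the open lunes. The field $\nabla F(\nabla u)$ is bounded, and it is continuous across the half-planes. So $u$ is a weak solution in $\R^3$, hence a minimizer.

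For $n>3$, view $\Sigma$ as a subset of $\R^3\times\{0\}$ with stress $(\sigma,0)$. Property (c) persists if we add the squares of the new variables to $\varphi$. We apply Lemma \ref{Extension} in $\R^n$, and let $u$ be independent of the new variables.

An affine change of the gradient variable moves $V$ to any four non-coplanar points. Finally, $D_F\subset V$ by construction. A proper subset of $V$ lies in a $2$-plane, so $D_F=V$ by \cite[Theorem 2.1]{M1}.
\end{proof}

\section{Appendix}
We prove Lemma \ref{Extension}. The three steps follow the scheme of \cite[Section 5.2]{M1}, where the data separate quadratically from their tangent planes. We use the following case of a theorem of Azagra and Mudarra \cite[Theorem 1.10]{AM}. If $K\subset\R^n$ is compact and $(f,\sigma)$ is continuous on $K$ and satisfies (b) on $K$, then $(f,\sigma)$ is the $1$-jet on $K$ of a convex function in $C^1(\R^n)$.

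\subsection{Local Extension}
Glue the functions from (c) by a partition of unity. They agree to first order on $\Sigma$, so on $\Sigma$ the Hessian of the result is a convex combination of their Hessians. We get a single $\varphi$ with the given jet, and with $D^2\varphi>0$ in a neighborhood of $\Sigma\setminus V$.

Take balls in this neighborhood, locally finite in $\R^n\setminus V$, whose concentric halves cover $\Sigma\setminus V$. The jet of $\varphi$ satisfies (b) in each ball. For distinct $p,p'\in\Sigma$ that lie in no common half ball, the left side of (b) is at least $\max\{b(p),b(p')\}$, where $b$ is continuous on $\Sigma$ and positive off $V$. This follows from compactness.

Now let $\rho$ be continuous on $\Sigma$, zero on $V$, and positive but sufficiently small elsewhere, and put $K=\bigcup_{p\in\Sigma}\overline B_{\rho(p)}(p)$. Then the jet of $\varphi$, completed by $(f,\sigma)$ on $V$, is continuous on the compact set $K$ and satisfies (b) there. Define $K'$ in the same way using $\rho/2$.

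\subsection{Global Extension}
Let $F_K$ be a $C^1$ convex extension of this jet from $K$. It has positive Hessian near each point of $K'\setminus V$.

Let $a\notin K'$. Among the tangent planes $\ell_p$ of the jet, $p\in K'$, choose one that maximizes $\ell_p(a)$. For small $\eta>0$ the quadratic
$$q=\ell_p+\eta\big(|\cdot-p|^2-\tfrac12|a-p|^2\big)$$
lies strictly below $F_K$ on $K'$. On a small closed ball around $a$, it lies strictly above all the planes $\ell_{p'}$ with $p'\in K'$. So the jet of $F_K$ on $K'$ and the jet of $q$ on this ball together satisfy (b). Let $F_a$ be a $C^1$ convex extension of them.

Countably many of the open balls cover $\R^n\setminus K'$. Let $\tilde F$ be a convex combination of $F_K$ and the corresponding $F_a$, with positive weights that decay so fast that the sum converges in $C^1_{loc}$. Then $\tilde F$ is convex and $C^1$, has the prescribed jet on $K'$, and is locally uniformly convex in $\R^n\setminus V$.

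\subsection{Smoothing}
Let $\{\chi_j\}$ be a locally finite partition of unity on $\R^n\setminus V$, where each $\chi_j$ has compact support either in the interior of $K'$ or in $\R^n\setminus\Sigma$. In the first case let $F_j=\tilde F$. In the second let $F_j$ be a mollification of $\tilde F$. Put $F=\sum\chi_jF_j$ off $V$, and $F=\tilde F$ on $V$. Then $F$ is smooth off $V$ and equals $\varphi$ near $\Sigma\setminus V$, and
$$D^2F=\sum_j\chi_jD^2F_j+\sum_j\Big(2\nabla\chi_j\odot\nabla(F_j-\tilde F)+(F_j-\tilde F)D^2\chi_j\Big),$$
where $\odot$ is the symmetric product. The first sum is locally bounded below by a positive multiple of the identity, uniformly for small mollification scales. We choose the scales so small that $D^2F>0$ off $V$, and that $F-\tilde F$ and its gradient tend to $0$ at $V$. Then $F\in C^1(\R^n)$. Its derivative is strictly increasing along every line, so $F$ is strictly convex. \qed

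\end{document}
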